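\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Lightlike Prisms, Shearing, and Conformally Flat Lorentz
  Metrics on Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$  \newline}

\def\C{\mbox{\boldmath{$C$}}}
\def\E{\mbox{\boldmath{$E$}}}
\def\H{\mbox{\boldmath{$H$}}}
\def\P{\mbox{\boldmath{$P$}}}
\def\Q{\mbox{\boldmath{$Q$}}}
\def\R{\mbox{\boldmath{$R$}}}
\def\Z{\mbox{\boldmath{$Z$}}}

\begin{document}

\maketitle

\begin{abstract}
  Let $\E$ be the $3$-dimensional Einstein universe.
  We construct closed hyperbolic $3$-manifolds, in infinitely
  many commensurability classes, which are quotients of open
  subsets of $\E$ by free Anosov subgroups of $PSp_4(\R)$.
  In particular, these manifolds carry conformally flat Lorentz
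  metrics.  The groups come from shearing a ring of involutions
  attached to a lightlike polygon.
\end{abstract}

\section{Introduction}

Let $\E$ be the space of oriented Lagrangian planes in the
symplectic vector space $(\R^4,\omega)$. This is the
{\it Einstein universe\/}.  It is a copy of $S^1 \times S^2$ with a
conformally flat Lorentz structure, on which $PSp_4(\R)$ acts
conformally.  It is the model for conformal Lorentz geometry in
dimension $3$, as the round sphere is for conformal Riemannian
geometry.  This paper answers the following question:
{\it Does some closed hyperbolic $3$-manifold carry a conformally flat
Lorentz metric?\/}

Metrics of constant curvature give no examples.  A closed Lorentz
$3$-manifold of constant curvature is complete, by [{\bf Ca\/}] and
[{\bf Kl\/}].  Its fundamental group is then virtually solvable in the
flat case [{\bf FG\/}], it is Seifert fibered in the anti-de Sitter
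case [{\bf KR\/}], and it does not exist in the de Sitter case
[{\bf CM\/}].

C. Frances [{\bf F1\/}], [{\bf F2\/}] found many more conformally flat
examples by developing a theory of Kleinian groups acting on $\E$.
His is the closest earlier work.  His Schottky manifolds, like those
of [{\bf CFL\/}], are assembled by gluing along tori or Klein
bottles, and they are not hyperbolic.  I know of no earlier closed
example which is hyperbolic.

The question has well known counterparts in the other geometries of
dimension $3$.  R. Schwartz [{\bf S1\/}] settled it for spherical CR
structures.  For flag structures, E. Falbel and R. Thebaldi
[{\bf FT\/}] found a cusped example, and the closed case is posed in
[{\bf FM\/}].  Here is the answer in the Lorentz case.

\begin{theorem}
  \label{one}
  For each odd $n \geq 3$ there is a closed orientable hyperbolic
  $3$-manifold $M_n$ which carries a conformally flat Lorentz metric
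  and whose invariant trace field contains $\cos(2\pi/n)$.
  It is the quotient of an open subset of $\E$ by a free Anosov
  group.  The manifolds $M_n$ fall into infinitely many
  commensurability classes.
\end{theorem}

Let $\P$ be the projective space of $\R^4$.  An Anosov group $\Gamma$
has a limit set $\Lambda \subset \P$ and a domain of discontinuity
$\Omega \subset \E$ with compact quotient.  (See \S \ref{anosov}.)
I will recognize $\Omega/\Gamma$ from a sign invariant of $\Lambda$.
Given $4$ points of $\P$, choose vectors $x_1,...,x_4$ representing
them and write $\omega_{ij}=\omega(x_i,x_j)$.  Call the points
{\it tangled\/} if the three numbers
\begin{equation}
  \label{tangle}
  \omega_{12}\,\omega_{34}, \hskip 30 pt
  \omega_{13}\,\omega_{42}, \hskip 30 pt
  \omega_{14}\,\omega_{23}
\end{equation}
are all positive or all negative.

\begin{theorem}
  \label{two}
  Let $\Gamma \subset PSp_4(\R)$ be a free Anosov group of rank at
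  least $2$.  Suppose that the following are true.
  \begin{enumerate}
  \item Any two distinct points of $\Lambda$ belong to a tangled
    quadruple in $\Lambda$.
  \item For any partition of $\Lambda$ into two nonempty closed sets,
    some tangled quadruple has two points in each set.
  \end{enumerate}
  Then $\Omega/\Gamma$ is a closed orientable hyperbolic $3$-manifold.
\end{theorem}

The groups that satisfy these conditions come from the prism
construction in Schwartz's paper [{\bf S2\/}] on the modular group in
$SL_3(\R)$.  There one takes a cyclic arrangement of flags and flats,
attaches an involution to each flat, shears the involutions along the
flats, and follows the signs of the invariants of the flags.  I do the
same in $PSp_4(\R)$, starting from the flags of a lightlike polygon.
I call the resulting groups {\it prism groups\/}.

\begin{theorem}
  \label{three}
  For any lightlike polygon and any sufficiently strong shear, the
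  even subgroup of the prism group is a free Anosov group of rank at
  least $3$ which satisfies both conditions of Theorem \ref{two}.
\end{theorem}

The proof of Theorem \ref{two} shows that no embedded torus in
$\Omega$ separates the components of $\E-\Omega$.  So, these free
Anosov groups have no Schottky subgroup of finite index.  Their limit
sets are linked at every scale, somewhat like Antoine's necklace.
Wild Cantor limit sets go back to [{\bf BC\/}] in the Riemannian
setting.  The idea of playing ping-pong with disconnected sets, which
I use to produce the linking, comes from the multicones of
[{\bf ABY\/}] and [{\bf BPS\/}].  I do not determine which hyperbolic
manifolds arise.
\newline

Here is the plan of the paper.
\begin{itemize}
\item In \S 2, I recall the Schottky groups and Schwartz's prisms, and
  explain what has to change.
\item In \S 3, I collect the facts I need about $\E$, Anosov groups,
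  and $3$-manifolds.
\item In \S 4, I show that a tangled quadruple determines a hyperbolic
  link in $\E$.
\item In \S 5, I construct the prism groups and prove
  Theorem \ref{three}.
\item In \S 6, I prove Theorem \ref{two}.
\item In \S 7, I use prisms with rotational symmetry to prove
  Theorem \ref{one}.
\end{itemize}

\section{The Classic Case}

This chapter is only for motivation.

\subsection{Schottky Groups}

The lightlike geodesics of $\E$ are circles, called {\it photons\/}.
Choose $2g \geq 4$ disjoint photons, with disjoint tubular
neighborhoods, and group them in pairs.  For each pair, choose a
conformal map which carries the outside of one tube onto the inside
of the other.  These maps generate a {\it Schottky group\/}
[{\bf F1\/}].  The quotient manifold is the exterior of the tubes,
with its boundary tori glued in pairs.

We will see that the photons are the strands of a closed braid in
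$S^1 \times S^2$.  Hence the boundary tori are $\pi_1$-injective, and
the quotient is never hyperbolic.

\subsection{Prisms and their Shears}

In [{\bf S2\/}], a {\it prism\/} consists of the three flats in
$SL_3(\R)/SO(3)$ which join three flags in cyclic order.  A polarity
centered on one of the flats, together with the rotation of the prism,
generates a copy of the modular group.  To {\it shear\/} the group is
to conjugate the polarity by a translation along its flat.  Shearing
turns the Pappus groups into Anosov groups.

If we copy this in $PSp_4(\R)$, using transverse flags and a strong
shear, we get groups of Schottky type.  The limit set breaks into
small clusters, and each cluster of photons sits inside its own tube.

We make two changes.  First, we make consecutive flags
non-transverse, so that consecutive photons meet and their clusters
run into each other.  Second, we use involutions defined by indefinite
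quadratic forms.  This splits each cluster into two parts, which pass
on opposite sides of the next cluster.

\section{Geometric Preliminaries}

\subsection{The Einstein Universe}
\label{einstein}

The material here is standard.  See [{\bf BCDGM\/}].
\newline
\newline
{\bf The Conformal Structure:\/}
The kernel of $\omega$ on $\wedge^2\R^4$ carries a quadratic form of
signature $(3,2)$, and the oriented Lagrangian planes are its null
rays.  This gives the conformal structure on $\E$.  The group
$PSp_4(\R)$ is connected, so it preserves orientation.  If a subgroup
acts freely and properly on an open subset of $\E$, then the quotient
inherits a conformally flat Lorentz structure.  A partition of unity
gives a metric in this conformal class.
\newline
\newline
{\bf Photons:\/}
The photon $\phi(x)$ of a point $x \in \P$ is the circle of oriented
Lagrangian planes which contain $x$.  The photons $\phi(x)$ and
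$\phi(y)$ are disjoint if and only if $\omega(x,y) \not = 0$.
\newline
\newline
{\bf The Time Function:\/}
Identify $\R^4$ with the quaternions so that
$\omega(x,y)=\langle ix,y\rangle$.  An oriented plane with positive
orthonormal basis $(x,y)$ determines the unit imaginary quaternions
$yx^{-1}$ and $x^{-1}y$. This identifies the space of oriented planes
with $S^2 \times S^2$.  The plane is Lagrangian if and only if
$yx^{-1}$ is orthogonal to $i$, which is to say that it equals
$$q_{\theta}=j\cos \theta+k \sin \theta$$
for some $\theta \in \R/2\pi\Z$.  Thus $\E=S^1 \times S^2$, and
$\theta$ is the first coordinate.

Left multiplication by $q_{\theta}$ is a complex structure on $\R^4$.
The level sphere $S_{\theta} \subset \E$ is the projective line of this
complex vector space. The photon $\phi(x)$ meets $S_{\theta}$ exactly
once, at the complex line through $x$.  So, every photon is a smooth
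section of $\theta$.  In particular, it generates $\pi_1(\E)$.  The
complement of one photon is an open solid torus, and the complement of
two disjoint photons is $T^2 \times \R$.

\subsection{Anosov Groups}
\label{anosov}

Let $s_1 \geq s_2$ denote the two largest singular values of a matrix.
We call a finitely generated group $\Gamma \subset PSp_4(\R)$
{\it Anosov\/} if there are $C,c>0$ such that
\begin{equation}
  \label{gap}
  s_2(\gamma)/s_1(\gamma) \leq Ce^{-c|\gamma|}
\end{equation}
for all $\gamma \in \Gamma$, where $|\gamma|$ is the word length.
By [{\bf KLP\/}] or [{\bf BPS\/}], this is equivalent to being Anosov
with respect to the stabilizer of a point of $\P$, in the sense of
[{\bf GW\/}].

Suppose that $\Gamma$ is Anosov and free of rank at least $2$.  We use
the following results from [{\bf GW\/}].  For the third one see
[{\bf GW\/}, \S 8], and compare [{\bf F1\/}].
\begin{enumerate}
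\item Each $\gamma \not = 1$ has an attracting point $\gamma_+ \in \P$.
  Its repelling plane is $\gamma_-^{\perp}$, where $\gamma_-$ is the
  attracting point of $\gamma^{-1}$.
\item The closure $\Lambda$ of the set of attracting points is a
  Cantor set, and $\omega(x,y) \not =0$ for distinct
  $x,y \in \Lambda$.
\item $\Gamma$ acts properly discontinuously and cocompactly on the
  open set
  $$\Omega=\E-\bigcup_{x \in \Lambda}\phi(x).$$
\end{enumerate}
We call the photons in this union the {\it limit photons\/}.

\begin{lemma}
  \label{dynamics}
  Let $\gamma \in \Gamma$ be nontrivial and let
  $K \subset \E-\phi(\gamma_-)$ be compact.  As $n \to +\infty$, the
  sets $\gamma^n(K)$ accumulate only on $\phi(\gamma_+)$.  Hence
  $\langle \gamma \rangle$ acts freely and properly on
  $\E-\phi(\gamma_+)-\phi(\gamma_-)$.
\end{lemma}

\startproof
A Lagrangian plane inside $\gamma_-^{\perp}$ must contain $\gamma_-$.
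So, each plane in $K$ contains a point of $\P$ at a definite distance
from $\gamma_-^{\perp}$.  The images of these points under $\gamma^n$
converge uniformly to $\gamma_+$.  For the last statement, apply this
to both $\gamma$ and $\gamma^{-1}$.
\endproof

\subsection{Three-Manifolds}
\label{facts}

All our $3$-manifolds are orientable, and all our spheres and tori are
smoothly embedded.  We call a torus {\it incompressible\/} if it is
$\pi_1$-injective.  Otherwise, by the Loop Theorem, it has a
compressing disk.  We use the following facts.  See [{\bf Ha\/}] for
the first two and [{\bf K\/}] for the last two.

\begin{itemize}
\item[{\bf A.\/}] A manifold covered by an irreducible manifold is
  irreducible.  A separating sphere in $S^1 \times S^2$ bounds a ball.
\item[{\bf B.\/}] A compressible torus in an irreducible manifold
  either bounds a solid torus or lies in a ball.
\item[{\bf C.\/}] A finite volume hyperbolic manifold is irreducible,
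  and each incompressible torus in it cuts off a single cusp.  A loop
  that can be homotoped into two different cusps is null-homotopic.
\item[{\bf D.\/}] A closed irreducible manifold with first Betti
  number at least $2$, and with no incompressible torus, is hyperbolic.
\end{itemize}

Fact D is Thurston's hyperbolization theorem for Haken manifolds,
combined with the Torus Theorem.  The condition on the Betti number
rules out the Seifert manifolds that have no incompressible torus.

\section{Tangled Quadruples}

Rescaling one of the vectors multiplies the three numbers in Equation
\ref{tangle} by a common factor.  Swapping two of the vectors permutes
the three numbers and changes all their signs.  So, being tangled is a
property of an unordered quadruple in $\P$.  This property is
invariant under $PSp_4(\R)$.

\begin{lemma}
  \label{link}
  If $x_1,...,x_4$ are tangled, then the complement of their photons
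  in $\E$ is a finite volume hyperbolic manifold with $4$ cusps.
\end{lemma}

\startproof
Order the points so that the numbers in Equation \ref{tangle} are
positive.  Define
\begin{equation}
  \Delta^{\theta}(x,y)=\langle iq_{\theta}x,y\rangle+
  \sqrt{-1}\ \omega(x,y).
\end{equation}
This form is alternating, because $i$ and $iq_{\theta}$ are imaginary.
Since $iq_{\theta}q_{\theta}=-i$, we have
$\Delta^{\theta}(q_{\theta}x,y)=\sqrt{-1}\,\Delta^{\theta}(x,y)$.
Hence $\Delta^{\theta}$ is a determinant form for the complex structure
$q_{\theta}$.  Write $\Delta_{ij}=\Delta^{\theta}(x_i,x_j)$ and
$$A=\Delta_{12}\Delta_{34}, \hskip 30 pt
B=\Delta_{13}\Delta_{42}, \hskip 30 pt
C=\Delta_{14}\Delta_{23}.$$
The Pl\"ucker relation says that $A+B+C=0$.  The point $[A:B:C]$ is the
cross ratio of the $4$ points where our photons cross $S_{\theta}$.  As
$\theta$ varies we get a loop $\lambda$ in the thrice-punctured sphere
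$${\cal M\/}=\{[A:B:C]:\ A+B+C=0,\ ABC \not =0\}.$$

The complement of the photons fibers over the circle, and the fiber is
a $4$-punctured sphere.  The monodromy is the class of $\lambda$ in
$\pi_1({\cal M\/})$, which is the pure mapping class group of the
fiber.  A nontrivial element of this group is pseudo-Anosov unless it
is a power of a loop around a puncture of $\cal M$.  See
[{\bf FaM\/}].  By Thurston's theorem on fibered manifolds
[{\bf O\/}], it suffices to show that $\lambda$ is nontrivial and is
not such a power.

The imaginary parts of $\Delta_{12}$ and $\Delta_{34}$ are $\omega_{12}$
and $\omega_{34}$, which have the same sign.  Hence $A$ never lies in
$[0,\infty)$.  The same goes for $B$ and $C$.  We take logarithms with
imaginary parts in $(0,2\pi)$ and set
$$u=\log A-\log C, \hskip 30 pt v=\log B-\log C.$$
Then $(u,v)$ is a closed lift of $\lambda$ to the covering space
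$$\widehat {\cal M\/}=\{(u,v) \in \C^2:\ e^u+e^v+1=0\}.$$
A nonzero power of a loop around a puncture changes $u$ or $v$ by a
nonzero multiple of $2\pi\sqrt{-1}$.  So, $\lambda$ is not such a power.

The map $(u,v) \to ({\rm Im\/}\,u,{\rm Im\/}\,v)$ sends
$\widehat {\cal M\/}$ into $\R^2-\{0\}$, because $e^u$ and $e^v$ cannot
both be positive.  Since
$\Delta^{\theta+\pi}=-\overline{\Delta^{\theta}}$, adding $\pi$ to
$\theta$ conjugates $A,B,C$.  This changes the signs of
${\rm Im\/}\,u$ and ${\rm Im\/}\,v$.  Therefore our loop in
$\R^2-\{0\}$ is an odd map of the circle, and it has odd winding
number.  Hence the lift of $\lambda$ is nontrivial, and so is $\lambda$.
\endproof

\section{The Prism Groups}

\subsection{Basic Definitions}
\label{prism}

Let $N \geq 4$.  A {\it lightlike polygon\/} is a sequence of vectors
$v_k \in \R^4$, indexed by $k \in \Z$, such that $v_{k+N}=\pm v_k$ (with
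the same sign for all $k$) and
$$\omega(v_k,v_m)=0 \quad {\rm if\ and\ only\ if} \quad
m \equiv k-1,\ k,\ k+1 \pmod N.$$
In this chapter we write $\omega_{k,m}=\omega(v_k,v_m)$.  The $N$ points
$[v_k] \in \P$ are distinct, because they are orthogonal to different
sets of vertices.  Each photon $\phi(v_k)$ meets its two neighbors and
misses the others.

The point $[v_k]$ and the Lagrangian plane spanned by $v_k,v_{k-1}$ make
a flag.  We extend $v_k,v_{k-1}$ to a basis $v_k,v_{k-1},f_k,f'_k$ such that
$$\omega(v_k,f_k)=\omega(v_{k-1},f'_k)=1$$
and the other four pairings vanish.  We give the $f_k$ and $f_k'$ the
same periodicity as the $v_k$.  Each basis determines a flat in the
symmetric space of $PSp_4(\R)$, asymptotic to the $k$th flag.  We call
this collection of bases a {\it lightlike prism\/}.

Write a vector in the $k$th basis as
$$x=\xi_1v_k+\xi_2v_{k-1}+\eta_1f_k+\eta_2f_k',
\hskip 20 pt \eta_1=\omega(v_k,x), \hskip 10 pt
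\eta_2=\omega(v_{k-1},x).$$
For $t \geq 1$ we define
\begin{equation}
  \label{sigma}
  \sigma_k(\xi,\eta)=(S\eta,-S^{-1}\xi), \hskip 30 pt
  S=\begin{pmatrix} t^4&t^3 \\ t^3&-t^2 \end{pmatrix}.
\end{equation}
Since $S$ is symmetric, $\sigma_k$ is symplectic.  Since
$\sigma_k^2=-I$, it is an involution in $PSp_4(\R)$.  It depends only on
$k$ mod $N$.  The map $\sigma_k$ is the conjugate of its value at $t=1$
by the translation ${\rm diag\/}(t^2,t,t^{-2},t^{-1})$ along the $k$th
flat.  We call $t$ the {\it strength\/} of the shear.

The {\it prism group\/} $W \subset PSp_4(\R)$ is the group generated by
the $\sigma_k$.  Its {\it even subgroup\/} $\Gamma$ consists of the words
of even length.
\newline
\newline
{\bf Example:\/}
Let $v_0,...,v_3$ be a basis with $\omega_{0,2}=\omega_{1,3}=1$ and the
other four pairings zero.  Set $v_{k+4}=-v_k$ and $f_k=v_{k+2}$ and
$f_k'=v_{k+1}$.  The map $v_k \to v_{k+1}$ is symplectic and permutes the
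$\sigma_k$.  Together with $\sigma_0$, it generates an image of
$\Z/4*\Z/2$, which plays the role of the modular group in [{\bf S2\/}].

\subsection{The Main Calculation}

Let $\epsilon=1/t$.  We look at a neighborhood of $[v_k]$ through the
linear isomorphism
\begin{equation}
  \Phi_k(a,b,c,d)=av_k+\epsilon b\, v_{k-1}+\epsilon^2(cf_k+df_k').
\end{equation}
For $m \not \equiv k$ define $T_{km}=\Phi_k^{-1}\sigma_k\Phi_m$.  Changing
$m$ by $N$ changes $T_{km}$ at most by a sign, so we may assume that
$k-1 \leq m \leq k+N-2$.

\begin{lemma}
  \label{calc}
  As $t \to \infty$, a suitable multiple of $T_{km}$ converges to the
  map which sends $(a,b,c,d)$ to
  $$\begin{array}{ll}
    \omega_{k,m}\ a\ (1,1,0,0) & {\rm if\ } m \not = k \pm 1, \\
    \omega_{k-1,k+1}\ a\ (1,-1,0,0) & {\rm if\ } m=k+1, \\
    \omega_{k,k-2}\ b\ (1,1,0,0) & {\rm if\ } m=k-1.
  \end{array}$$
  In each case the coefficient $\omega_{*,*}$ is nonzero.
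\end{lemma}

\startproof
Let $x=\Phi_m(a,b,c,d)$, where $(a,b,c,d)$ is bounded.  Let $(\xi,\eta)$
be the coordinates of $x$ in the $k$th basis.  We have
$$S\eta=t^4\big(\eta_1+\epsilon \eta_2,\
\epsilon(\eta_1-\epsilon \eta_2)\big), \hskip 20 pt
S^{-1}=\frac 12\begin{pmatrix} t^{-4}&t^{-3} \\ t^{-3}&-t^{-2}
\end{pmatrix}=O(\epsilon^2).$$
Therefore
\begin{equation}
  \label{Tkm}
  t^{-4}\,T_{km}(a,b,c,d)=
  (\eta_1+\epsilon \eta_2,\ \eta_1-\epsilon \eta_2,\ 0,\ 0)+O(\epsilon^4).
\end{equation}
Also
$$\eta_1=a\,\omega_{k,m}+\epsilon b\,\omega_{k,m-1}+O(\epsilon^2),
\hskip 20 pt
\epsilon \eta_2=\epsilon a\,\omega_{k-1,m}+O(\epsilon^2).$$

If $m \not = k \pm 1$, then $\eta_1 \to a\,\omega_{k,m}$ and
$\epsilon \eta_2 \to 0$.  If $m=k+1$, then $\eta_1=O(\epsilon^2)$ and
$\epsilon \eta_2=\epsilon a\,\omega_{k-1,k+1}+O(\epsilon^2)$.  If $m=k-1$,
then $\eta_1=\epsilon b\,\omega_{k,k-2}+O(\epsilon^2)$ and
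$\epsilon \eta_2=O(\epsilon^2)$.  Now substitute into Equation \ref{Tkm},
and divide by $\epsilon$ in the last two cases.
\endproof

\subsection{The Limit Set}
\label{limit}

We use the Euclidean metric on the affine patch $a=1$ of projective
space.  Let $U^{\pm}$ be the closed ball of radius $1/2$ about
$[1:\pm 1:0:0]$, and let $U=U^+ \cup U^-$.  On $U^{\pm}$ we have
$\pm b \geq 1/2$.  So, $U$ misses the kernels of the limiting maps in
Lemma \ref{calc}.  Hence, on a neighborhood of $U$, each projective map
$T_{km}$ converges smoothly to a constant.

Let $B_k^{\pm}=\Phi_k(U^{\pm})$ and $B_k=B_k^+ \cup B_k^-$.  These subsets
of $\P$ depend only on $k$ mod $N$, and they shrink to $[v_k]$ as
$t \to \infty$.  We take $t$ so large that the following are true.
\begin{itemize}
\item The $N$ sets $B_k$ are disjoint.
\item $\sigma_k(B_{k+1}) \subset B_k^-$, and $\sigma_k(B_m) \subset B_k^+$
  for $m \not \equiv k,k+1$.
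\item Each $T_{km}$ is $\frac 12$-Lipschitz on $U$.
\end{itemize}

\begin{lemma}
  \label{isanosov}
  $\Gamma$ is an Anosov group, and is free of rank $N-1$.
\end{lemma}

\startproof
By the Ping-Pong Lemma, $W$ is the free product of $N$ copies of $\Z/2$.
Hence $\Gamma$ is free of rank $N-1$.  Let
$g=\sigma_{k_1}...\sigma_{k_{\ell}}$ be a reduced word and choose
$m \not \equiv k_{\ell}$.  Then
$$\Phi_{k_1}^{-1}\,g\,\Phi_m=T_{k_1k_2}\,T_{k_2k_3}\,...\,T_{k_{\ell}m}$$
is $2^{-\ell}$-Lipschitz on $U$.  So, at some point $[x] \in \P$, the
derivative of $g$ in the round metric has norm at most $C2^{-\ell}$.
Here $C$ does not depend on $g$.

Take $x$ to be a unit vector, and let $\pi$ be the orthogonal
projection to the Euclidean complement of $gx$.  The norm of the
derivative is $\|\pi g\|/\|gx\|$.  Since $g-\pi g$ has rank $1$, we have
$\|\pi g\| \geq s_2(g)$.  Also $\|gx\| \leq s_1(g)$.  Hence
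$s_2(g)/s_1(g) \leq C2^{-\ell}$.  This gives Equation \ref{gap}.
\endproof

Call a sequence $(k_1,k_2,...)$ in $\Z/N$ {\it reduced\/} if consecutive
terms are different.  For such a sequence, the sets
$\sigma_{k_1}...\sigma_{k_{\ell-1}}(B_{k_{\ell}})$ are nested and shrink to
a point.  This gives a continuous, injective, $W$-equivariant map from
the space of reduced sequences into $\P$.

An infinite order element of $W$ is conjugate to a cyclically reduced
word.  Such a word contracts some $B_k$ into itself, so its attracting
point is the image of a periodic sequence.  Hence the attracting points
are the images of the eventually periodic sequences.  These are dense,
and so the image of our map is the limit set $\Lambda$ of $\Gamma$.

From now on we identify $\Lambda$ with the space of reduced sequences.
Let $\Lambda_k=\Lambda \cap B_k$.  This is the set of sequences that
start with $k$.  Given $x \in \Lambda_k$, we define $\tau(x)=-1$ if the
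second term of $x$ is $k+1$, and $\tau(x)=+1$ otherwise.  Thus
$\tau(x)=\pm 1$ according as $x \in B_k^{\pm}$.  Both values occur on each
$\Lambda_k$.

\subsection{The Signs}

We represent $x \in \Lambda_k$ by the vector $\Phi_k(1,b,c,d)$.  The sign
of $b$ is $\tau(x)$.  If $y \in \Lambda_{k+1}$, then
$$\omega(x,y)=\epsilon b\,\omega_{k-1,k+1}+O(\epsilon^2).$$
If $y \in \Lambda_{k+2}$, then $\omega(x,y)=\omega_{k,k+2}+O(\epsilon)$.
The error terms are uniform on $U$.  Let $e_k$ be the sign of
$\omega_{k-1,k+1}$.  We take $t$ so large that, for all $x \in \Lambda_k$,
\begin{equation}
  \label{signs}
  {\rm sign\/}\ \omega(x,y)=
  \begin{cases}
    \tau(x)\,e_k & {\rm if\ } y \in \Lambda_{k+1}, \\
    e_{k+1} & {\rm if\ } y \in \Lambda_{k+2}.
  \end{cases}
\end{equation}

\begin{lemma}[Linking]
  \label{linking}
  Let $x \in \Lambda_{k+1}$ and
  $y \in \Lambda-\Lambda_k-\Lambda_{k+1}$.  There are two points of
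  $\Lambda_k$ which form a tangled quadruple with $x$ and $y$.
\end{lemma}

\startproof
The points $p=\sigma_k(x)$ and $q=\sigma_k(y)$ lie in $\Lambda_k$, with
$\tau(p)=-1$ and $\tau(q)=+1$.  Choose $w \in \Lambda_{k+1}$ and
$z \in \Lambda_{k+2}$.  By Equation \ref{signs}, the two products
$$\omega(p,z)\,\omega(w,q), \hskip 30 pt \omega(p,w)\,\omega(q,z)$$
both have sign $-e_ke_{k+1}$.  The remaining product in Equation
\ref{tangle}, for the quadruple $(p,q,z,w)$, is
$\omega(p,q)\,\omega(z,w)$.  Here $\omega(p,q)$ is nonzero and does not
depend on $w$, while $\omega(z,w)$ has sign $-\tau(w)e_{k+1}$.  So, for
the right choice of $\tau(w)$, the quadruple $(p,q,z,w)$ is tangled.

Now apply $\sigma_k$.  This sends $p,q$ back to $x,y$, and it sends $z,w$
into $\Lambda_k$.
\endproof

\subsection{The Two Conditions}

Given Lemma \ref{isanosov}, the next two lemmas finish the proof of
Theorem \ref{three}.  In both proofs we are free to apply elements of
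$W$, because these preserve $\Lambda$ and send tangled quadruples to
tangled quadruples.

\begin{lemma}
  Any two distinct points $x,y \in \Lambda$ belong to a tangled
  quadruple in $\Lambda$.
\end{lemma}

\startproof
Removing the common initial word, we arrange that $x \in \Lambda_i$ and
$y \in \Lambda_j$ with $i \not \equiv j$.  If $j \not \equiv i-1$, we use
the Linking Lemma with $k=i-1$.  If $j \equiv i-1$, then
$i \not \equiv j-1$, and we do the same with $x$ and $y$ swapped.
\endproof

\begin{lemma}
  If $\Lambda$ is partitioned into nonempty closed sets $A$ and $B$,
  then some tangled quadruple has two points in each.
\end{lemma}

\startproof
Call a finite reduced word {\it mixed\/} if it begins both a sequence in
$A$ and a sequence in $B$.  The empty word is mixed.  By compactness
there are only finitely many mixed words.  Take a longest one, and apply
its inverse to the partition.  After this, every $\Lambda_k$, with at
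most one exception, lies entirely in $A$ or entirely in $B$, and both
cases occur.  A cycle minus one vertex is connected.  So, after
possibly swapping the names, there is some $k$ with
$\Lambda_k \subset A$ and $\Lambda_{k+1} \subset B$.

Suppose that $B$ has a point $y$ outside $\Lambda_{k+1}$.  Choose
$x \in \Lambda_{k+1}$.  The Linking Lemma joins $x,y \in B$ to two points
of $\Lambda_k \subset A$.

Otherwise $B=\Lambda_{k+1}$.  Choose $x \in \Lambda_{k+2}$ and
$y \in \Lambda_k$.  The Linking Lemma, with $k+1$ in place of $k$, joins
$x,y \in A$ to two points of $B$.
\endproof

\section{Recognizing the Manifolds}

In this chapter we prove Theorem \ref{two}.  Let $\Gamma$ be as in that
theorem, and let $M=\Omega/\Gamma$.

\subsection{The Main Argument}

Since $\Gamma$ is torsion-free, $M$ is a closed orientable $3$-manifold.
Each set $\Omega \cap S_{\theta}$ is a sphere minus a Cantor set, and so
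is connected.  Hence $\Omega$ is connected.  Hence $\pi_1(M)$ maps onto
$\Gamma$, and the first Betti number of $M$ is at least $2$.

A closed orientable surface in $\Omega$ misses a photon, and photons
generate $H_1(\E)$.  So, the surface separates $\E$.  In particular, a
sphere in $\Omega$ bounds a ball in $\E$.  Each limit photon misses the
sphere and is essential in $\E$, so it misses the ball.  Thus $\Omega$ is
irreducible.  By Fact A, so is $M$.

By Fact D, it remains to rule out an incompressible torus in $M$.  The
image of its fundamental group in the free group $\Gamma$ would be
trivial or infinite cyclic.  In the first case, the torus lifts to an
incompressible torus in $\Omega$.  In the second case, it lifts to a
$\pi_1$-injective annulus in $\Omega$ which is invariant under a
nontrivial element of $\Gamma$ and has compact quotient.  The next two
sections rule out these cases.

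\subsection{Tori}

\begin{lemma}
  \label{oneside}
  If $T \subset \Omega$ is a torus, then all the limit photons lie on
  the same side of $T$.
\end{lemma}

\startproof
Otherwise the two sides of $T$ partition $\Lambda$ into two nonempty
closed sets.  By Condition 2, there is a tangled quadruple with two
photons on each side.  By Lemma \ref{link}, the complement of these
$4$ photons is hyperbolic, and $T$ separates two of its cusps from the
other two.  But Facts B and C say that any torus in such a manifold has
at most one cusp on one of its sides.
\endproof

\begin{lemma}
  $\Omega$ contains no incompressible torus.
\end{lemma}

\startproof
Suppose that $T$ is such a torus.  Let $Y$ and $Y'$ be the closures of
the two components of $\E-T$.  By Lemma \ref{oneside} we may assume that
$Y \subset \Omega$.  Then $T$ is incompressible in $Y$.

Perturb $T$ so that $\theta$ restricts to a circle-valued Morse function
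on $T$ with distinct critical values.  We claim that some regular level
contains a circle which is essential in $T$.  Cut $T$ along finitely
many regular levels, so that the pieces are disks, annuli, and pairs of
pants.  If every cutting circle bounded a disk in $T$, then the
complement of the maximal such disks would be a surface of genus $1$
inside a single piece.  This is impossible, and the claim follows.

Let $S_{\theta}$ be such a level.  Among the circles of
$S_{\theta} \cap T$ that are essential in $T$, choose one, $c$, which
bounds a disk $D \subset S_{\theta}$ with no other essential circle
inside.  The component of $D-T$ next to $c$ is a planar surface whose
other boundary circles bound disks in $T$.  So, $c$ is null-homotopic in
$Y$ or in $Y'$.  The former is impossible.  Hence $c$ lies in the kernel
of the map
$$H_1(T;\Q) \to H_1(Y';\Q).$$
Since $T=\partial Y'$, this kernel has dimension $1$.  So, $c$ spans it.

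Since $c$ is essential in $\Omega$, both disks of $S_{\theta}-c$ meet limit
photons.  Choose one limit photon through each disk, and let
$X \cong T^2 \times \R$ be the complement of these two photons.  The
circle $c$ is the core of the annulus $X \cap S_{\theta}$, so it is
nonzero in $H_1(X;\Q)$.

An incompressible torus in $X$ is nonzero in $H_2(X)$, and therefore
separates the two ends of $X$.  Our torus $T$ does not separate them,
because both photons lie in $Y'$.  So, $T$ has a compressing disk in
$X$.  This disk cannot lie in $Y$, so it lies in $Y'$.  Its boundary is
then a nonzero multiple of $c$ in $H_1(T;\Q)$.  Hence $c$ is zero in
$H_1(X;\Q)$, a contradiction.
\endproof

\subsection{Annuli}

\begin{lemma}
  Let $\gamma \in \Gamma$ be nontrivial.  Let $A \subset \Omega$ be an
  embedded $\gamma$-invariant annulus such that
  $A/\langle \gamma \rangle$ is a torus.  Then the core $c$ of $A$ is
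  null-homotopic in $\Omega$.
\end{lemma}

\startproof
By Condition 1, the points $\gamma_+$ and $\gamma_-$ belong to a tangled
quadruple in $\Lambda$.  Let $X_4 \supset \Omega$ be the complement of its
$4$ photons.  By Lemma \ref{link}, $X_4$ is hyperbolic.  The loop $c$ is
homotopic in $A$ to $\gamma^n(c)$ for all $n \in \Z$.  By Lemma
\ref{dynamics}, these loops go out the cusp at $\phi(\gamma_{\pm})$ as
$n \to \pm \infty$.  By Fact C, the loop $c$ is null-homotopic in $X_4$.
So, $c$ is also null-homotopic in the larger manifold
$$X=\E-\phi(\gamma_+)-\phi(\gamma_-) \cong T^2 \times \R.$$

By Lemma \ref{dynamics} and Fact A, the quotient
$X/\langle \gamma \rangle$ is an irreducible manifold.  In it,
$A/\langle \gamma \rangle$ is an embedded compressible torus.  The
fundamental group of this torus maps onto $\langle \gamma \rangle$, so
the torus does not lie in a ball.  By Fact B, it bounds a solid torus.
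The fundamental group of the solid torus is $\Z$, and it maps onto
$\langle \gamma \rangle$, so this map is an isomorphism.  Hence the
preimage of the solid torus in $X$ is a copy of $D^2 \times \R$ with
boundary $A$.

Every limit photon in $X$ misses $A$ and is essential in $\E$.  So, it
misses our copy of $D^2 \times \R$.  This copy therefore lies in
$\Omega$, and $c$ bounds a disk in it.
\endproof

This completes the proof of Theorem \ref{two}.  Together with Theorem
\ref{three} and the example in \S \ref{prism}, it already gives a closed
hyperbolic manifold with a conformally flat Lorentz metric.

\section{Symmetric Prisms and Commensurability}

In this chapter we prove Theorem \ref{one}.  Fix an odd $n \geq 3$, and
let $\zeta=\exp(\pi\sqrt{-1}/n)$.

\subsection{The Polygon}

We now identify $\R^4$ with $\C^2$ in such a way that
$$\omega={\rm Im\/}\ h, \hskip 30 pt
h(x,y)=x_1\overline y_1-x_2 \overline y_2.$$
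Multiplication by $\zeta$ is symplectic.  It defines an element
$r \in PSp_4(\R)$ of order $n$.  Define
\begin{equation}
  v_0=(1,0), \hskip 15 pt v_1=(1,2), \hskip 15 pt
  v_2=\Big(\zeta,\frac{\zeta-1}{2}\Big), \hskip 15 pt
  v_{k+3}=\zeta v_k.
\end{equation}

\begin{lemma}
  \label{polygon}
  These vectors form a lightlike polygon with $N=3n$, and
  $h(v_k,v_k) \not =0$ for all $k$.
\end{lemma}

\startproof
We have $v_{k+3n}=-v_k$.  We compute that
$$h(v_0,v_1)=h(v_1,v_2)=h(v_2,v_3)=1,$$
$$h(v_0,v_0)=1, \hskip 20 pt h(v_1,v_1)=-3, \hskip 20 pt
h(v_2,v_2)=\cos^2(\pi/2n).$$
So, $h(v_k,v_{k+e})$ is real and nonzero for all $k$ and all
$e \in \{-1,0,1\}$.  Given $k$ and $m$, write $m=k+e+3p$ with such an $e$.
Then $h(v_k,v_m)=\zeta^{-p}\,h(v_k,v_{k+e})$.  This is real if and only if
$n$ divides $p$, which happens if and only if $m \equiv k+e$ mod $3n$.
\endproof

We complete the polygon to a prism so that $f_{k+3}=\zeta f_k$ and
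$f'_{k+3}=\zeta f'_k$.  Then $r\sigma_kr^{-1}=\sigma_{k+3}$.  Hence $r$
normalizes $\Gamma$ and preserves $\Lambda$ and $\Omega$.  We take $t$
large and set $M_n=\Omega/\Gamma$.  By Theorems \ref{two} and
\ref{three}, this is a closed orientable hyperbolic manifold.  By
\S \ref{einstein}, it carries a conformally flat Lorentz metric.

\subsection{The Trace Field}

\begin{lemma}
  For $t$ large, $r$ induces a diffeomorphism of $M_n$ which has order
  $n$ and has a fixed point.
\end{lemma}

\startproof
Suppose that $r^j$ acts trivially on $M_n$.  Since $\Omega$ is connected,
$r^j$ agrees on $\Omega$ with an element of $\Gamma$, and so
$r^j \in \Gamma$.  Since $\Gamma$ is torsion-free, $n$ divides $j$.

The form $h$ vanishes on the complex line $\Pi$ through $(1,1)$.  So,
$\Pi$ is a Lagrangian plane.  With its complex orientation, it is a
point of $\E$ fixed by $r$.  By Lemma \ref{polygon}, $\Pi$ contains none
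of the $v_k$.  For $t$ large, it misses all the sets $B_k$ and so contains
no point of $\Lambda$.  That is, $\Pi \in \Omega$.
\endproof

Let $p \in M_n$ be a fixed point.  We use the following theorem of Borel
and Conner-Raymond [{\bf CR\/}]: A finite group which acts effectively on
a closed aspherical manifold, fixing a point, acts faithfully on the
fundamental group based at that point.  Thus $r$ induces an automorphism
of $\pi_1(M_n,p)$ of order exactly $n$.

By Mostow rigidity, this automorphism is conjugation by a unique
isometry $R$ of $\H^3$.  By uniqueness, $R$ has order $n$.  Since $n$ is
odd, $R$ preserves orientation.  The group generated by $\pi_1(M_n)$ and
$R$ is a lattice in $PSL_2(\C)$ which contains $\pi_1(M_n)$ with finite
index.

The {\it invariant trace field\/} of a lattice is generated by the
traces of the squares of its elements.  It is a number field, and it
depends only on the commensurability class.  See [{\bf MR\/}, Ch. 3].
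The trace of $R^2$ is $2\cos(2\pi j/n)$ for some $j$ prime to $n$.  Hence
the invariant trace field of $M_n$ contains $\cos(2\pi/n)$.  The degree
of this number over $\Q$ tends to $\infty$ with $n$.  So, each
commensurability class contains $M_n$ for only finitely many $n$.  This
completes the proof of Theorem \ref{one}.

\section{References}

\noindent
[{\bf ABY\/}] A. Avila, J. Bochi, J.-C. Yoccoz, {\it Uniformly
  hyperbolic finite-valued $SL(2,\R)$-cocycles\/}, Comment. Math. Helv.
{\bf 85\/} (2010)
\vskip 9 pt \noindent
[{\bf BC\/}] M. Bestvina, D. Cooper, {\it A wild Cantor set as the limit
  set of a conformal group action on $S^3$\/}, Proc. Amer. Math. Soc.
{\bf 99\/} (1987)
\vskip 9 pt \noindent
[{\bf BCDGM\/}] T. Barbot, V. Charette, T. Drumm, W. Goldman, K. Melnick,
{\it A primer on the $(2+1)$ Einstein universe\/}, in Recent Developments
in Pseudo-Riemannian Geometry, Eur. Math. Soc. (2008)
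\vskip 9 pt \noindent
[{\bf BPS\/}] J. Bochi, R. Potrie, A. Sambarino, {\it Anosov
  representations and dominated splittings\/}, J. Eur. Math. Soc.
{\bf 21\/} (2019)
\vskip 9 pt \noindent
[{\bf Ca\/}] Y. Carri\`ere, {\it Autour de la conjecture de L. Markus sur
  les vari\'et\'es affines\/}, Invent. Math. {\bf 95\/} (1989)
\vskip 9 pt \noindent
[{\bf CFL\/}] V. Charette, D. Francoeur, R. Lareau-Dussault,
{\it Fundamental domains in the Einstein universe\/}, Topology Appl.
{\bf 174\/} (2014)
\vskip 9 pt \noindent
[{\bf CM\/}] E. Calabi, L. Markus, {\it Relativistic space forms\/},
Ann. of Math. {\bf 75\/} (1962)
\vskip 9 pt \noindent
[{\bf CR\/}] P. Conner, F. Raymond, {\it Manifolds with few periodic
  homeomorphisms\/}, Lecture Notes in Math. {\bf 299\/}, Springer (1972)
\vskip 9 pt \noindent
[{\bf F1\/}] C. Frances, {\it Lorentzian Kleinian groups\/},
Comment. Math. Helv. {\bf 80\/} (2005)
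\vskip 9 pt \noindent
[{\bf F2\/}] C. Frances, {\it Sur les vari\'et\'es lorentziennes dont le
  groupe conforme est essentiel\/}, Math. Ann. {\bf 332\/} (2005)
\vskip 9 pt \noindent
[{\bf FaM\/}] B. Farb, D. Margalit, {\it A Primer on Mapping Class
  Groups\/}, Princeton University Press (2012)
\vskip 9 pt \noindent
[{\bf FG\/}] D. Fried, W. Goldman, {\it Three-dimensional affine
  crystallographic groups\/}, Adv. in Math. {\bf 47\/} (1983)
\vskip 9 pt \noindent
[{\bf FM\/}] E. Falbel, M. Mion-Mouton, {\it Geometric surgeries of
  three-dimensional flag structures and non-uniformizable examples\/},
arXiv 2406.02053
\vskip 9 pt \noindent
[{\bf FT\/}] E. Falbel, R. Santos Thebaldi, {\it A flag structure on a
  cusped hyperbolic $3$-manifold\/}, Pacific J. Math. {\bf 278\/} (2015)
\vskip 9 pt \noindent
[{\bf GW\/}] O. Guichard, A. Wienhard, {\it Anosov representations:
  domains of discontinuity and applications\/}, Invent. Math.
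{\bf 190\/} (2012)
\vskip 9 pt \noindent
[{\bf Ha\/}] A. Hatcher, {\it Notes on Basic $3$-Manifold Topology\/},
Cornell University
\vskip 9 pt \noindent
[{\bf K\/}] M. Kapovich, {\it Hyperbolic Manifolds and Discrete
  Groups\/}, Birkh\"auser (2001)
\vskip 9 pt \noindent
[{\bf Kl\/}] B. Klingler, {\it Compl\'etude des vari\'et\'es lorentziennes
  \`a courbure constante\/}, Math. Ann. {\bf 306\/} (1996)
\vskip 9 pt \noindent
[{\bf KLP\/}] M. Kapovich, B. Leeb, J. Porti, {\it A Morse lemma for
  quasigeodesics in symmetric spaces and euclidean buildings\/},
Geom. Topol. {\bf 22\/} (2018)
\vskip 9 pt \noindent
[{\bf KR\/}] R. Kulkarni, F. Raymond, {\it $3$-dimensional Lorentz
  space-forms and Seifert fiber spaces\/}, J. Diff. Geom. {\bf 21\/} (1985)
\vskip 9 pt \noindent
[{\bf MR\/}] C. Maclachlan, A. Reid, {\it The Arithmetic of Hyperbolic
  $3$-Manifolds\/}, Graduate Texts in Math. {\bf 219\/}, Springer (2003)
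\vskip 9 pt \noindent
[{\bf O\/}] J.-P. Otal, {\it Le th\'eor\`eme d'hyperbolisation pour les
  vari\'et\'es fibr\'ees de dimension $3$\/}, Ast\'erisque {\bf 235\/} (1996)
\vskip 9 pt \noindent
[{\bf S1\/}] R. E. Schwartz, {\it Real hyperbolic on the outside, complex
  hyperbolic on the inside\/}, Invent. Math. {\bf 151\/} (2003)
\vskip 9 pt \noindent
[{\bf S2\/}] R. E. Schwartz, {\it Patterns of Geodesics, Shearing, and
  Anosov Representations of the Modular Group\/}, arXiv 2412.18457

\end{document}
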